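\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\ex}{\mathrm e}
\renewcommand{\d}{\mathrm d}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\CAT}{\mathrm{CAT}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Harmonic map flow via convex minimization]
{Harmonic map flow into spaces with curvature bounded above via convex minimization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the harmonic map heat flow from a closed Riemannian manifold into a compact geodesic space with curvature bounded above has a global weak solution for every datum of finite energy. The solution is locally Lipschitz outside a closed set of parabolic codimension at least two. This extends the theorem of Chen and Struwe to singular targets, with no sign condition on the curvature and no restriction on the image. The flow is obtained as a limit of the unique minimizers of convex Weighted Energy-Dissipation functionals, defined on trajectories in the cone over the target.
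\end{abstract}

\maketitle

\section{Introduction}

We study the harmonic map heat flow, namely the $L^2$-gradient flow
\begin{equation}\label{flow}
\partial_tu+\operatorname{grad}E(u)=0\,,\qquad u(0)=u_0\,,\qquad
E(u):=\frac12\int_M|\nabla u|^2\,\d x\,.
\end{equation}
The domain $M$ is a closed Riemannian manifold of dimension $n$. The target $X$ is a compact geodesic space with curvature bounded above in the sense of Alexandrov. Examples are compact Riemannian manifolds, possibly with boundary \cite{ABB}, and all connected finite polyhedra, endowed with a suitable piecewise spherical metric \cite[Ch.~II.5]{BH}.

When $X$ is a smooth closed manifold, Chen \& Struwe \cite{CS} proved that \eqref{flow} has a global, partially regular weak solution. For singular targets, existence and regularity are known under nonpositive curvature, where $E$ is convex and no singularities form. We settle here the question of whether the Chen--Struwe theorem holds for singular targets with an arbitrary upper curvature bound.

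Up to scaling, $X$ is the unit sphere of a $\CAT(0)$ cone $Y$. As for the round sphere, \eqref{flow} then takes the form $\partial_tu-\Delta u=|\nabla u|^2u$. We give a meaning to this equation by requiring that
\begin{equation}\label{weak}
(\partial_t-\Delta)\ip up\ \geq\ |\nabla u|^2\ip up\qquad\forall\,p\in X
\end{equation}
in distributions, where $\ip up:=\cos\min\{d_X(u,p),\pi\}$. For smooth $X$ this is equivalent to the usual weak formulation, see Proposition~\ref{prop:equiv}.

Our tool is the Weighted Energy-Dissipation (WED) principle. We follow the scheme used by Scarpa \& Stefanelli \cite{SS} for stochastic equations: minimize a convex functional of the whole trajectory, estimate the solution of its Euler--Lagrange problem, and take the causal limit. Our functional acts on $Y$-valued maps with $v(0)=u_0$ and reads
\begin{equation}\label{WED}
I_\eps(v):=\int_0^\infty\!\!\int_M\ex^{-t/\eps}
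\left(\frac\eps2|\partial_tv|^2+\frac12|\nabla v|^2+\frac{(1-|v|^2)^2}{32\eps}\right)\d x\,\d t\,.
\end{equation}
The last term penalizes the distance from $X$. It is not convex, but its size is tuned so that $I_\eps$ is. The content of Theorem~\ref{thm:main} is that
\begin{center}
\begin{minipage}{0.84\linewidth}
$I_\eps$ has exactly one minimizer $u_\eps$. Along subsequences, $u_\eps$ converges as $\eps\to0$ to a global weak solution of \eqref{flow}, which is locally Lipschitz outside a closed set whose time slices have finite $\mathcal H^{n-2}$ measure.
\end{minipage}
\end{center}
This is the size of the singular set obtained for smooth targets in \cite{CS,Cheng}. Singularities cannot be excluded \cite{CD}. Formally, the minimizer solves the elliptic equation
\[
-\eps\partial_t^2u_\eps+\partial_tu_\eps-\Delta u_\eps=\frac{1-|u_\eps|^2}{8\eps}\,u_\eps\,,
\]
so that a single limit recovers both causality and the constraint $u\in X$.

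The smooth theory starts with Eells \& Sampson \cite{ES}, for nonpositively curved targets. General targets were treated by Struwe \cite{St85} for $n=2$. The result of \cite{CS} combines a penalization, used for spheres by Chen \cite{Chen}, with the monotonicity formula of \cite{St88}.

Harmonic maps into $\CAT(0)$ spaces go back to Gromov \& Schoen \cite{GS}, Korevaar \& Schoen \cite{KS}, and Jost \cite{Jost}. The stationary theory for $\CAT(1)$ targets is developed in \cite{Serb,BF1,BF2,ZZZ}. The flow into $\CAT(0)$ spaces was constructed by Mayer \cite{Mayer}. Its Lipschitz regularity is a recent result of Lin, Segatti, Sire, \& Wang \cite{LSSW}, Zhang \& Zhu \cite{ZZ}, and Lin \& Wang \cite{LW}. These papers are the closest to ours, and \cite{LSSW} already uses a WED functional. To our knowledge, no counterpart of \cite{St85} or \cite{CS} was available for singular targets.

The WED principle originates in the work of Ilmanen \cite{Ilm}. Mielke \& Stefanelli \cite{MS} applied it to gradient flows, and observed that it yields convex functionals for semiconvex energies. For abstract flows in metric spaces see \cite{RSSS,GQ}.

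There are three difficulties. First, the penalization of \cite{CS} requires a smooth embedding of $X$ in a Euclidean space. We penalize in the cone instead. Lifting maps to the cone is a known device in the stationary theory \cite{BF1}.

Secondly, there is no equation to differentiate. Bochner inequalities for harmonic maps into singular spaces are proved in \cite{KS,Freidin,ZZZ}, but we need one for the penalized problem, uniformly in $\eps$. We deduce it from scalar inequalities such as \eqref{weak}, which are in the spirit of Ishihara \cite{Ish}, by doubling the variables as in Kru\v zkov \cite{Kru}.

Thirdly, the monotonicity formula rests on local balances of energy and momentum. Here minimality in space-time is essential, for both balances follow from inner variations of $I_\eps$. As in \cite{Ilm}, we regard the minimizer as a travelling wave in one more dimension. The balances then take their exact parabolic form.

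Section~\ref{sec:main} contains the setting and the statements. The minimizers are studied in Section~\ref{sec:reg} and their limit in Section~\ref{sec:lim}. Section~\ref{sec:equiv} compares \eqref{weak} with other notions of solution.

\section{Main result}\label{sec:main}

We work under the following assumptions.
\begin{description}
\item[H0] $M$ is a closed connected smooth Riemannian manifold of dimension $n\geq2$.
\item[H1] $(X,d_X)$ is a compact geodesic space which is locally $\CAT(\kappa)$ for some $\kappa\in\R$.
\item[H2] $u_0\in W^{1,2}(M;X)$. We set $E_0:=E(u_0)$.
\end{description}
By compactness, all sufficiently small geodesic triangles in $X$ satisfy the $\CAT(\kappa)$ inequality. Hence $X$ becomes $\CAT(1)$ once $d_X$ is multiplied by a large constant. This multiplies the energy and the squared $L^2$-distance by the same factor, and so leaves \eqref{flow} unchanged. We fix such a normalization throughout.

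Let $Y$ be the Euclidean cone over $X$, with vertex $o$. For $a=(r,\xi)$ and $b=(r',\xi')$ in $Y$ we set
\[
|a|:=r\,,\quad \ip ab:=rr'\cos\min\{d_X(\xi,\xi'),\pi\}\,,\quad d^2(a,b):=|a|^2+|b|^2-2\ip ab\,,
\]
and we identify $X$ with $\{|a|=1\}$. The space $(Y,d)$ is proper, and it is $\CAT(0)$ by Berestovskii's theorem \cite[Thm.~II.3.14]{BH}. Let $s\mapsto[a,b]_s$, $s\in[0,1]$, be the geodesic from $a$ to $b$. It lies in a flat sector or passes through $o$, so that
\begin{equation}\label{flat}
|[a,b]_s|^2=(1-s)^2|a|^2+2s(1-s)\ip ab+s^2|b|^2\,.
\end{equation}
Triangle comparison and Reshetnyak's quadrilateral comparison \cite[\S2.1]{KS} give
\begin{gather}
d^2([p,a]_\alpha,[p,b]_\beta)\leq\alpha\beta\,d^2(a,b)+(\alpha-\beta)\big(\alpha d^2(a,p)-\beta d^2(b,p)\big)\,,\label{tri}\\
d^2([a,b]_{\frac12},[a',b']_{\frac12})\leq\tfrac12d^2(a,a')+\tfrac12d^2(b,b')-\tfrac14\big(d(a,b)-d(a',b')\big)^2\,,\label{mid}\\
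|d^2(a,p)-d^2(a,p')-d^2(a',p)+d^2(a',p')|\leq2\,d(a,a')\,d(p,p')\,.\label{four}
\end{gather}
For $p=o$, \eqref{tri} is an identity, valid for the dilations $\alpha a,\beta b$ with any $\alpha,\beta\geq0$.

Sobolev maps are those of \cite{KS}. We use the following facts from \cite[Ch.~1 and \S2.3]{KS}, for a $Y$-valued $W^{1,2}$ map $v$ on a Riemannian domain of dimension $m$.
\begin{itemize}
\item[(S1)] There is an integrable field $\Pi=\Pi_v$ of nonnegative symmetric bilinear forms such that, for each smooth vector field $Z$ with flow $\Psi_h$,
\[
d(v\circ\Psi_h,v)/|h|\to|\partial_Zv|:=\Pi(Z,Z)^{1/2}\quad\text{in }L^2_{\rm loc}\,.
\]
The energy density is $|\nabla v|^2=\operatorname{tr}\Pi$. If $f:Y\to\R$ is Lipschitz, then $|\partial_Zf(v)|\leq\operatorname{Lip}(f)|\partial_Zv|$.
\item[(S2)] Total and directional energies, also with continuous nonnegative weights, are lower semicontinuous in $L^2$. Rellich's theorem holds for maps into a compact subset of $Y$.
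\item[(S3)] Let $\vartheta\geq0$ be smooth and compactly supported. As $h\to0$,
\[
h^{-m-2}\int\vartheta\big(\dist^2(y,y')/h^2\big)\,d^2(v(y),v(y'))\,\d y'\rightharpoonup c_\vartheta|\nabla v|^2(y)
\]
locally as measures, where $c_\vartheta:=\frac1m\int_{\R^m}|\xi|^2\vartheta(|\xi|^2)\,\d\xi$. The local masses are bounded by a multiple of the energy.
\end{itemize}
Maps with bounded energy density are locally Lipschitz. For these, Kirchheim's theorem \cite{Kir} gives $d^2(v(z+\xi),v(z))=\Pi(z)(\xi,\xi)+o(|\xi|^2)$ in coordinates, at almost every $z$.

On $X$ the distances $d$ and $d_X$ are equivalent, and their ratio tends to one on the diagonal. They thus define the same Sobolev maps and energies. For maps of space and time, $\nabla$ refers to space only. A map in $W^{1,2}(M\times(0,T);Y)$ is a continuous curve in $L^2(M;Y)$, with
\begin{equation}\label{holder}
\int_Md^2(v(t),v(t'))\leq(t'-t)\int_t^{t'}\!\!\int_M|\partial_tv|^2\qquad\text{for }t<t'\,.
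\end{equation}

A \emph{weak solution} on $(0,T)$ is a map $u\in W^{1,2}(M\times(0,T);X)$ satisfying \eqref{weak}. It is \emph{global} if this holds for all $T$. We minimize $I_\eps$ on
\[
\mathcal V:=\big\{v:\ v\in W^{1,2}(M\times(0,T);Y)\ \ \forall\,T>0\,,\ \ v(0)=u_0\big\}\,.
\]
Finally, $\mathcal P^n$ denotes the $n$-dimensional Hausdorff measure for the parabolic distance $\max\{\dist(x,x'),|t-t'|^{1/2}\}$, and $\Sigma_t$ is the slice at time $t$ of a set $\Sigma\subset M\times\R$.

\begin{thm}[Existence and partial regularity]\label{thm:main}
Assume {\bf H0}--{\bf H2}. The following holds with constants $c,C>0$ depending only on $M$.
\begin{itemize}
\item[i)] \emph{(Minimization)} For each $\eps>0$, $I_\eps$ is convex along pointwise geodesics and has exactly one minimizer $u_\eps\in\mathcal V$. Moreover, $|u_\eps|\leq1$.\smallskip

\item[ii)] \emph{(Euler--Lagrange problem)} The map $u_\eps$ is locally Lipschitz in $M\times(0,\infty)$. Set
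\[
L_\eps:=\partial_t-\eps\partial_t^2-\Delta\,,\quad
G_\eps:=\eps|\partial_tu_\eps|^2+|\nabla u_\eps|^2\,,\quad
\Lambda_\eps:=\frac{1-|u_\eps|^2}{8\eps}\,.
\]
Then, in distributions and with equality for $p=o$,
\begin{equation}\label{EL}
L_\eps d^2(u_\eps,p)\leq-2G_\eps+\Lambda_\eps\big(d^2(u_\eps,p)+|u_\eps|^2-|p|^2\big)\qquad\forall\,p\in Y\,.
\end{equation}

\item[iii)] \emph{(Convergence)} Every sequence $\eps\to0$ has a subsequence along which $u_\eps\to u$ in $C([0,T];L^2(M;Y))$ for all $T$, where $u$ is a global weak solution with $u(0)=u_0$ satisfying {\rm iv)--vi)} below and
\begin{equation}\label{energy}
E(u(t))+\int_0^t\!\!\int_M|\partial_tu|^2\leq E_0\qquad\forall\,t\geq0\,.
\end{equation}

\item[iv)] \emph{(Partial regularity)} Outside a relatively closed set $\Sigma\subset M\times(0,\infty)$, the convergence is locally uniform and $u$ is locally Lipschitz in space and time. For all $t>0$ and $0<a<b$,
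\[
\mathcal H^{n-2}(\Sigma_t)\leq CE_0\,,\qquad
\mathcal P^n\big(\Sigma\cap(M\times[a,b])\big)\leq C(b-a)E_0\,.
\]

\item[v)] \emph{(Lipschitz data)} Let $|\nabla u_0|\leq\ell$ and $T_0:=c/(1+\ell^2)$. Then $\Sigma_t=\emptyset$ and $|\nabla u(t)|\leq C\ell$ for $t\leq T_0$, and the whole family $u_\eps$ converges on $[0,T_0]$. On every interval $[0,T]$ free of singular times, $u$ is the only continuous weak solution with datum $u_0$. If also $E_0\leq c\,T_0^{(n-2)/2}$, then $\Sigma=\emptyset$.\smallskip

\item[vi)] \emph{(Long-time behavior)} For some $t_k\to\infty$, $u(t_k)$ converges in $L^2$ to a time-independent weak solution. The latter is locally Lipschitz outside a closed subset of $M$ of finite $\mathcal H^{n-2}$ measure.
\end{itemize}
\end{thm}

By restarting the minimization at singular times we also extend the existence theorem of \cite{St85}.

\begin{cor}[Surfaces]\label{cor:surf}
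If $n=2$, there is a global weak solution with datum $u_0$ which satisfies \eqref{energy} and is locally Lipschitz in $M\times(0,\infty)$ outside finitely many points.
\end{cor}

The next statement justifies our notion of solution.

\begin{prop}[Consistency]\label{prop:equiv}
Every weak solution $u$ satisfies, in distributions,
\begin{equation}\label{EVI}
\frac12\frac{\d}{\d t}\int_Md^2(u,w)+E(u)\leq E(w)+\frac12\int_M|\nabla u|^2d^2(u,w)\quad\forall\,w\in W^{1,2}(M;X)\,.
\end{equation}
If $X$ is a smooth closed manifold, \eqref{weak} is equivalent to the usual weak formulation of the harmonic map heat flow.
\end{prop}

When $|\nabla u|\leq\ell$, \eqref{EVI} gives the evolution variational inequality with parameter $-\ell^2$, which is the standard notion of gradient flow in a metric space \cite{AGS}. We make no uniqueness claim past the first singular time.

Parts i and ii of Theorem~\ref{thm:main} are proved in Section~\ref{sec:reg}. Parts iii--vi and Corollary~\ref{cor:surf} are proved in Section~\ref{sec:lim}, and Proposition~\ref{prop:equiv} in Section~\ref{sec:equiv}. The letters $c,C$ denote positive constants depending only on $M$.

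\section{The regularized problem}\label{sec:reg}

Here $\eps>0$ is fixed. We write $F(\rho):=(1-\rho)^2/(32\eps)$ and
\[
e_\eps:=\tfrac12G_\eps+F(|u_\eps|^2)\,,\qquad\text{and note that}\qquad F'(|u_\eps|^2)=-\tfrac12\Lambda_\eps\,.
\]

\subsection{Existence and uniqueness of the minimizer}
The constant trajectory gives $\inf I_\eps\leq\eps E_0$. Let $v,w\in\mathcal V$ have finite $I_\eps$, and set $f:=d(v,w)$ and $\bar v:=[v,w]_{1/2}$. By \eqref{mid}, $\bar v\in\mathcal V$ and
\[
|\partial_t\bar v|^2\leq\tfrac12|\partial_tv|^2+\tfrac12|\partial_tw|^2-\tfrac14|\partial_tf|^2\,,\qquad
|\nabla\bar v|^2\leq\tfrac12|\nabla v|^2+\tfrac12|\nabla w|^2\,.
\]
On $\R^2$ the Hessian of $F(|\cdot|^2)$ is at least $-1/(8\eps)$. Hence \eqref{flat} gives
\[
F(|\bar v|^2)\leq\tfrac12F(|v|^2)+\tfrac12F(|w|^2)+f^2/(64\eps)\,.
\]
Since $f(0)=0$, integration by parts yields $\int_0^\infty\ex^{-t/\eps}f^2\leq4\eps^2\int_0^\infty\ex^{-t/\eps}|\partial_tf|^2$. Altogether,
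\begin{equation}\label{convex}
I_\eps(\bar v)\leq\frac12I_\eps(v)+\frac12I_\eps(w)-\frac1{64\eps}\int_0^\infty\!\!\int_M\ex^{-t/\eps}d^2(v,w)\,.
\end{equation}
Minimizing sequences are therefore Cauchy in the weighted $L^2$-distance. By (S2) and Fatou's lemma $I_\eps$ is lower semicontinuous, and \eqref{holder} preserves the initial condition. So a minimizer exists. Uniqueness and convexity follow from \eqref{convex} and lower semicontinuity. The radial retraction onto $\{|a|\leq1\}$ is $1$-Lipschitz and does not increase $F(|\cdot|^2)$, whence $|u_\eps|\leq1$. This proves Part i.

\subsection{Outer variations}
Fix $p\in Y$ and $0\leq\psi\in C_c^\infty(M\times(0,\infty))$. For small $\sigma>0$ let $\alpha:=1-\sigma\psi$ and $v:=[p,u_\eps]_\alpha\in\mathcal V$. From \eqref{tri}, (S1), and \eqref{flat} we get
\begin{align*}
|\partial_Zv|^2&\leq\alpha^2|\partial_Zu_\eps|^2+(\partial_Z\alpha)\,\partial_Z\big(\alpha d^2(u_\eps,p)\big)\,,\\
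|v|^2&=|u_\eps|^2-\sigma\psi\big(d^2(u_\eps,p)+|u_\eps|^2-|p|^2\big)+O(\sigma^2)\,.
\end{align*}
Insert these in $I_\eps(v)\geq I_\eps(u_\eps)$, divide by $\sigma$, and let $\sigma\to0$. With $D:=d^2(u_\eps,p)$ we find
\[
\iint\ex^{-t/\eps}\Big(\eps\,\partial_t\psi\,\partial_tD+\nabla\psi\cdot\nabla D+2\psi G_\eps-\psi\Lambda_\eps\big(D+|u_\eps|^2-|p|^2\big)\Big)\leq0\,.
\]
The choice $\psi=\ex^{t/\eps}\varphi$ gives \eqref{EL}. For $p=o$ both signs of $\sigma$ are allowed, so equality holds.

\subsection{Inner variations}
On $N:=M\times\R$, with points $y=(x,s)$, consider the travelling wave
\[
U(x,s,t):=u_\eps(x,t+\sqrt\eps\,s)\qquad\text{in}\quad O_\eps:=\{t+\sqrt\eps\,s>0\}\,.
\]
Let $e,\Lambda$ be obtained from $e_\eps,\Lambda_\eps$ by the same substitution. Then $G_\eps$ corresponds to $|\nabla U|^2$, the gradient being that of $N$. Moreover, $\Pi=\Pi_U$ satisfies $\Pi(\partial_s,\cdot)=\sqrt\eps\,\Pi(\partial_t,\cdot)$.

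For each $t$, the map $U(\cdot,t)$ minimizes $\int\omega\,(\frac12|\nabla U|^2+F(|U|^2))$ under compactly supported perturbations, where $\omega:=\ex^{-s/\sqrt\eps}$. Compose it with the flow of $Z/\omega$, for a smooth field $Z$ compactly supported in its domain. Changing variables and differentiating gives
\begin{equation}\label{momentum}
\int_N\big(\Pi(\partial_t,Z)+\Pi:\nabla Z-e\Div Z\big)=0\,.
\end{equation}
Here $\Pi:\nabla Z=\sum_i\Pi(\xi_i,\nabla_{\xi_i}Z)$ for an orthonormal frame $(\xi_i)$ of $N$. The first term comes from $\nabla\log\omega=-\eps^{-1/2}\partial_s$.

Take $Z=\eps^{-1/2}\varphi\,\partial_s$. Since $\partial_se=\sqrt\eps\,\partial_te$ in distributions, we obtain
\begin{equation}\label{balance}
\frac{\d}{\d t}\int_Ne\varphi=\int_N\big(e\,\partial_t\varphi-\varphi|\partial_tU|^2-\Pi(\partial_t,\nabla\varphi)\big)\qquad\forall\,\varphi\in C_c^\infty(O_\eps)\,.
\end{equation}
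In the original variables, the same choice gives
\begin{equation}\label{balance2}
\iint\big(\varphi|\partial_tu_\eps|^2+\Pi_{u_\eps}(\partial_t,\nabla\varphi)\big)
=\iint\big(e_\eps-\eps|\partial_tu_\eps|^2\big)\partial_t\varphi
\end{equation}
for all Lipschitz $\varphi$ with compact support in $M\times(0,\infty)$.

The global estimate follows as in \cite{ST,RSSS}. Set
\[
K(t):=\int_M|\partial_tu_\eps|^2\,,\quad J(t):=\int_Me_\eps-\eps K(t)\,,\quad
H(t):=\frac1\eps\int_t^\infty\!\!\int_M\ex^{(t-t')/\eps}e_\eps\,\d x\,\d t'\,.
\]
By \eqref{balance2}, $J'=-K$. Also $\eps H'=H-J-\eps K$. Hence $\ex^{-t/\eps}(H-J)$ is constant. The constant is zero, because $\ex^{-t/\eps}H\to0$ and $\ex^{-t/\eps}J$ is integrable. Since $H\geq0$ and $H(0)=I_\eps(u_\eps)/\eps\leq E_0$, we conclude that
\begin{equation}\label{global}
\int_0^\infty K\leq E_0\,,\qquad
\frac1{b-a}\int_a^b\!\!\int_Me_\eps+\int_0^aK\leq E_0+\frac{\eps E_0}{b-a}\qquad(0\leq a<b)\,.
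\end{equation}

\subsection{Doubling of variables}
In this subsection $N$ is either $M$ or $M\times\R$, $m:=\dim N$, and $L:=\partial_t-\Delta$ is the heat operator of $N$. Let $O\subset N\times\R$ be open. We call $(v,\Lambda)$ a \emph{solution pair} in $O$ if $v\in W^{1,2}_{\rm loc}(O;Y)$, $|v|\leq1$, $0\leq\Lambda\in L^1_{\rm loc}(O)$, and
\begin{equation}\label{pair}
Ld^2(v,p)\leq-2|\nabla v|^2+\Lambda\big(d^2(v,p)+|v|^2-|p|^2\big)\qquad\forall\,p\in Y\,.
\end{equation}
By \eqref{EL}, the travelling wave $(U,\Lambda)$ is a solution pair in $O_\eps$. Expanding $d^2$ shows that an $X$-valued Sobolev map $u$ satisfies \eqref{weak} if and only if $(u,|\nabla u|^2)$ is a solution pair.

Fix $0\leq\vartheta\in C_c^\infty([0,1))$ with $\int_{\R^m}\vartheta(|\xi|^2)\,\d\xi=1$. For small $h$ let
\[
q:=\dist(y,y')\,,\qquad k_h(y,y'):=h^{-m}\vartheta(q^2/h^2)\,.
\]
Let $A:T_yN\to T_{y'}N$ be parallel transport along the short geodesic. Then $A\nabla_yq^2=-\nabla_{y'}q^2$, and both $\Delta_yq^2$ and $\Delta_{y'}q^2$ equal $2m+O(q^2)$. For a unit vector $\xi\in T_yN$, the field $y'\mapsto A\xi$ has divergence $O(q)$. Consequently,
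\begin{equation}\label{kernel}
|(\Delta_y-\Delta_{y'})k_h|\leq Ch^{-m}1_{\{q<h\}}\,,\qquad
|\xi\cdot\nabla_yk_h+\Div_{y'}(k_hA\xi)|\leq Ch^{1-m}1_{\{q<h\}}\,.
\end{equation}

\begin{lem}\label{lem:mixed}
Let $v,w$ be bounded $Y$-valued $W^{1,2}$ maps on an open subset of $N$, and let $D(y,y'):=d^2(v(y),w(y'))$. For almost every $y$ at distance more than $h$ from the boundary,
\[
\Big|\int\nabla_yk_h\cdot\nabla_yD\,\d y'\Big|\leq|\nabla v|(y)\Big(2\int k_h|\nabla w|\,\d y'+Ch^{1-m}\int_{\{q<h\}}\sqrt D\,\d y'\Big)\,.
\]
\end{lem}

\begin{proof}
For $p$ in a countable dense subset of $Y$, let $b_y(p)$ be the gradient at $y$ of $d^2(v,p)$. By \eqref{four} and (S1), for almost every $y$ and all $\xi\in T_yN$,
\[
|\xi\cdot b_y(p)-\xi\cdot b_y(p')|\leq2|\partial_\xi v|(y)\,d(p,p')\,,\qquad|b_y(p)|\leq2|\nabla v|(y)\,d(v(y),p)\,.
\]
Thus $b_y$ extends continuously to $Y$, and $\nabla_yD=b_y(w(y'))$.

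Fix such a point $y$ and an orthonormal basis $(\xi_i)$ of $T_yN$. The function $f_i:=\xi_i\cdot b_y(w(\cdot))$ is Sobolev, with $|\partial_{A\xi_i}f_i|\leq2|\partial_{\xi_i}v|(y)\,|\partial_{A\xi_i}w|$. The integral to be estimated is $\sum_i\int(\xi_i\cdot\nabla_yk_h)f_i\,\d y'$. By \eqref{kernel} and integration by parts, it equals $\sum_i\int k_h\,\partial_{A\xi_i}f_i\,\d y'$ up to the last term in the statement. The frame $(A\xi_i)$ is orthonormal, so the Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{lem}\label{lem:double}
Let $(v,\Lambda)$ and $(w,\tilde\Lambda)$ be solution pairs in $O$. Evaluating $v,\Lambda$ at $(y,t)$ and $w,\tilde\Lambda$ at $(y',t)$, set
\[
D:=d^2(v,w)\,,\qquad
S:=(\Lambda+\tilde\Lambda)D+(\Lambda-\tilde\Lambda)(|v|^2-|w|^2)-2\big(|\nabla v|-|\nabla w|\big)^2\,.
\]
On each open $O'\Subset O$ and for small $h$,
\begin{equation}\label{double}
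L\int k_hD\,\d y'\leq\int k_hS\,\d y'+Ch^2|\nabla v|^2+Ch^{-m}\int_{\{q<h\}}D\,\d y'\,.
\end{equation}
If $|v|=|w|=1$, then, with all functions evaluated at the same point,
\begin{equation}\label{kato}
Ld^2(v,w)\leq(\Lambda+\tilde\Lambda+C)\,d^2(v,w)-2\big(|\nabla v|-|\nabla w|\big)^2\,.
\end{equation}
\end{lem}

\begin{proof}
Write \eqref{pair} for $v$ with $p=w(y',t')$, and for $w$ with $p=v(y,t)$. Test both with $\psi(y,y',t)\theta_\delta(t-t')$, where $\psi\geq0$ and $\theta_\delta$ is a mollifier. Integrate in the remaining variables and add. The derivatives of $\theta_\delta$ cancel, and letting $\delta\to0$ gives
\[
(\partial_t-\Delta_y-\Delta_{y'})D\leq S-4|\nabla v||\nabla w|\,.
\]
On the other hand, in distributions,
\[
L\int k_hD\,\d y'=\int\Big(k_h(\partial_t-\Delta_y-\Delta_{y'})D-2\nabla_yk_h\cdot\nabla_yD-D(\Delta_y-\Delta_{y'})k_h\Big)\d y'\,.
\]
Apply Lemma~\ref{lem:mixed} on almost every time slice. Together with \eqref{kernel} and $2h|\nabla v|\sqrt D\leq h^2|\nabla v|^2+D$, it yields \eqref{double}. Since $k_h$ is an approximate identity and $D$ is bounded, \eqref{kato} follows as $h\to0$.
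\end{proof}

We also need the mean value inequality for merely integrable subsolutions. Fix $r_0\leq1$ smaller than the injectivity radius of $M$, and set $P_r(y,t):=B_r(y)\times(t-r^2,t+r^2)$. If $r\leq r_0$, $\lambda\geq0$, and $0\leq f\in L^1(P_r)$, then
\begin{equation}\label{mean}
Lf\leq\lambda r^{-2}f\ \text{ in }P_r\qquad\Longrightarrow\qquad
\esssup_{P_{r/2}}f\leq C\ex^{2\lambda}r^{-m-2}\int_{P_r}f\,.
\end{equation}
Indeed, multiplication by $\ex^{-\lambda t/r^2}$ reduces this to $\lambda=0$. For a cutoff $\zeta$ equal to one on $P_{3r/4}$ we then have $L(\zeta f)\leq f(\partial_t\zeta+\Delta\zeta)-2\Div(f\nabla\zeta)$. Duhamel's formula and the Gaussian bounds for the heat kernel and its gradient give \eqref{mean}.

\subsection{Uniform estimates}
We return to the travelling wave, so that $N=M\times\R$ and $m=n+1$.

\begin{prop}[Bochner inequality]\label{prop:bochner}
The map $U$ is locally Lipschitz, and $Le\leq8e^2+Ce$ in $O_\eps$.
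\end{prop}

\begin{proof}
Set $G:=|\nabla U|^2$ and $\rho:=|U|^2$. Use \eqref{double} with both pairs equal to $(U,\Lambda)$. As $\Lambda$ is a decreasing function of $\rho$, we have $S\leq(\Lambda(y,t)+\Lambda(y',t))D$. Divide by $c_\vartheta h^2$ and let $h\to0$, using (S3) on time slices.

The bound $\Lambda\leq1/(8\eps)$ first gives $LG\leq(1/(4\eps)+C)G$. By \eqref{mean}, $G$ is locally bounded, so $u_\eps$ and $U$ are locally Lipschitz. Now $\Lambda$ is known to be continuous, and the same limit gives
\[
LG\leq(2\Lambda+C)G\,.
\]
The case $p=o$ of \eqref{EL} reads $L\rho=-2G+2\Lambda\rho$. Since $F$ is convex,
\[
LF(\rho)\leq F'(\rho)L\rho=\Lambda G-\Lambda^2\rho\,.
\]
Therefore $Le\leq2\Lambda G-\Lambda^2\rho+Ce$. Where $\rho\geq1/2$, we have $2\Lambda G-\Lambda^2\rho\leq2G^2\leq8e^2$. Where $\rho<1/2$, we have $\Lambda\leq8F(\rho)$, and so $2\Lambda G\leq16F(\rho)G\leq8e^2$.
\end{proof}

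This completes the proof of Part ii. The next two statements follow the arguments of Struwe \cite{St88} and Schoen \cite{Sch}. We give the proofs in order to show that they only use \eqref{momentum}, \eqref{balance}, and Proposition~\ref{prop:bochner}.

\begin{lem}[Monotonicity]\label{lem:mono}
Let $r\leq r_0$ and $P_r(z_0)\Subset O_\eps$. For $z_1\in P_{r/2}(z_0)$ and $\varrho\leq r/4$,
\[
\varrho^{-m}\int_{P_\varrho(z_1)}e\leq Cr^{-m}\int_{P_r(z_0)}e\,.
\]
\end{lem}

\begin{proof}
Write $z_i=(y_i,t_i)$ and set
\[
q:=\dist(\cdot,y_1)\,,\qquad\tau:=t_1+2\varrho^2-t\,,\qquad\gamma:=\tau^{-m/2}\ex^{-q^2/(4\tau)}
\]
for $t_1-r^2/2<t<t_1+\varrho^2$. Let $\chi\in C_c^\infty(B_{r/2}(y_1))$ be a cutoff equal to one on $B_{r/4}(y_1)$, with $|\nabla\chi|\leq C/r$. Take $\varphi=\chi^2\gamma$ in \eqref{balance} and subtract \eqref{momentum} with $Z=\chi^2\nabla\gamma$. With $W:=\partial_t+\nabla\log\gamma$ this gives
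\begin{align*}
\frac{\d}{\d t}\int e\chi^2\gamma
&=\int\chi^2\big(e(\partial_t\gamma+\Delta\gamma)-\gamma\,\Pi:\nabla^2\log\gamma\big)\\
&\quad+\int\big(2e\chi\nabla\chi\cdot\nabla\gamma-\chi^2\gamma\,\Pi(W,W)-2\chi\gamma\,\Pi(W,\nabla\chi)\big)\,.
\end{align*}
Since $\Pi\geq0$, the last integrand is at most $2e(|\nabla\chi||\nabla\gamma|+\gamma|\nabla\chi|^2)\leq Cr^{-m-2}e$. Moreover, $\operatorname{tr}\Pi\leq2e$ on $TN$, and
\[
\partial_t\gamma+\Delta\gamma\leq\frac{Cq^2}\tau\gamma\,,\qquad
-\nabla^2\log\gamma\leq\frac{1+Cq^2}{2\tau}\,,\qquad
q^2\gamma\leq\sqrt\tau\,\gamma+C\,.
\]
For the last bound, distinguish whether $q^2\leq\sqrt\tau$ or not. Thus $\Phi(t):=\tau\int e\chi^2\gamma$ satisfies
\[
\Phi'\leq C\tau^{-1/2}\Phi+Cr^{-m}\int_{B_r(y_0)}e\,.
\]
At some time in $(t_1-r^2/2,t_1-r^2/4)$ we have $\Phi\leq Cr^{-m}\int_{P_r(z_0)}e$. By Gronwall's lemma this persists, with a larger $C$, up to $t_1+\varrho^2$. For $|t-t_1|<\varrho^2$ we have $\Phi(t)\geq c\varrho^{2-m}\int_{B_\varrho(y_1)}e$. Integrating in $t$ concludes the proof.
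\end{proof}

Cylinders in $M\times\R$ are denoted by $Q_r(x,t):=B_r(x)\times(t-r^2,t+r^2)$.

\begin{prop}[Small-energy regularity]\label{prop:small}
There is $\eta>0$, depending only on $M$, with the following property. If $z=(x,t)$, $2\sqrt\eps\leq r\leq r_0$, $r^2<t$, and $\int_{Q_r(z)}e_\eps\leq\eta r^n$, then
\[
\esssup_{Q_{r/16}(z)}e_\eps\leq Cr^{-n-2}\int_{Q_r(z)}e_\eps\,.
\]
\end{prop}

\begin{proof}
Let $R:=r/2$, and let $P_\sigma$ denote cylinders centered at $((x,0),t)$. Then $P_R\Subset O_\eps$ and
\[
R^{-m}\int_{P_R}e\leq Cr^{-n}\int_{Q_r(z)}e_\eps\leq C\eta\,.
\]
Set $a(\sigma):=\esssup_{P_\sigma}e$ and $\Theta:=\sup_{0<\sigma<R/2}(R/2-\sigma)^2a(\sigma)$. This is finite by Proposition~\ref{prop:bochner}.

Suppose that $\Theta>32$. Choose $\sigma$ with $(R/2-\sigma)^2a(\sigma)\geq\Theta/2$, and put $\varrho:=a(\sigma)^{-1/2}$. Then $\varrho\leq(R/2-\sigma)/4$, and the definition of $\Theta$ gives $a(\sigma+\varrho)\leq8\varrho^{-2}$. Pick $z_1\in P_\sigma$ with $\esssup_{P_{\varrho/2}(z_1)}e\geq\varrho^{-2}/2$. On $P_\varrho(z_1)\subset P_{\sigma+\varrho}$ we have $Le\leq C\varrho^{-2}e$. By \eqref{mean} and Lemma~\ref{lem:mono},
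\[
\frac12\leq C\varrho^{-m}\int_{P_\varrho(z_1)}e\leq C\eta\,,
\]
which is false for small $\eta$.

Hence $\Theta\leq32$, so $e\leq512R^{-2}$ and $Le\leq CR^{-2}e$ on $P_{R/4}$. One more application of \eqref{mean} gives $e\leq CR^{-m-2}\int_{P_R}e$ on $P_{R/8}$, which implies the claim.
\end{proof}

\section{The asymptotics as $\eps\searrow0$}\label{sec:lim}

\subsection{Compactness}\label{ss:comp}
By \eqref{global}, $u_\eps$ is bounded in $W^{1,2}(M\times(0,T);Y)$ for every $T$, and it takes values in a compact set. By (S2) and \eqref{holder}, a subsequence converges in $C([0,T];L^2(M;Y))$ for every $T$ to a Sobolev map $u$ with $u(0)=u_0$. The bound on $F(|u_\eps|^2)$ forces $|u|=1$. Letting first $\eps\to0$ and then $b\searrow a$ in \eqref{global} gives \eqref{energy}, by lower semicontinuity.

Along a further subsequence, $e_\eps\,\d x\,\d t$ converges weakly$^*$ to a Radon measure $\mu$. By \eqref{global} and (S2), $\mu=\mu_t\,\d t$ with
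\begin{equation}\label{mu}
\mu_t(M)\leq E_0\,,\qquad\mu_t\geq\tfrac12|\nabla u(t)|^2\,\d x\qquad\text{for a.e. }t>0\,.
\end{equation}

\subsection{The singular set}\label{ss:sing}
Define
\[
\Sigma:=\big\{z=(x,t)\in M\times(0,\infty):\ \mu(\overline Q_r(z))\geq\eta r^n\ \text{ whenever }0<r\leq r_0,\ r^2<t\big\}\,.
\]
Let $z\notin\Sigma$. For some $r$, Proposition~\ref{prop:small} applies for all small $\eps$ and gives
\begin{equation}\label{sup}
\limsup_{\eps\to0}\ \esssup_{Q_{r/16}(z)}e_\eps\leq Cr^{-n-2}\mu(\overline Q_r(z))\,.
\end{equation}
So $\mu$ has bounded density on $Q_{r/16}(z)$, and this cylinder does not meet $\Sigma$. Hence $\Sigma$ is relatively closed.

Let $0<a\leq b$ and let $r$ be small. Choose a maximal family of points of $\Sigma\cap(M\times[a,b])$ at mutual parabolic distance larger than $2r$. The corresponding cylinders $\overline Q_r$ are disjoint. By \eqref{mu}, their number is at most
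\begin{equation}\label{count}
\eta^{-1}r^{-n}(b-a+2r^2)E_0\,.
\end{equation}
The cylinders $\overline Q_{2r}$ cover $\Sigma\cap(M\times[a,b])$. Letting $r\to0$ proves the bound on $\mathcal P^n$ in Part iv and, for $a=b$, the bound on $\mathcal H^{n-2}$.

\subsection{Passage to the limit in the equation}\label{ss:eq}
Let $Q$ be a cylinder with closure in the regular set $(M\times(0,\infty))\setminus\Sigma$. By \eqref{sup}, the maps $u_\eps$ are equi-Lipschitz in space near $\overline Q$. Since they converge in $C([0,T];L^2)$, they converge uniformly on $Q$.

Let $G$ be a weak$^*$ limit point of $G_\eps$ in $L^\infty(Q)$. By (S2), $G\geq|\nabla u|^2$. We have
\[
2\Lambda_\eps|u_\eps|^2=2G_\eps+L_\eps|u_\eps|^2\,,
\]
where $|u_\eps|\to1$ uniformly and $\Lambda_\eps\geq0$. Thus, along the same subsequence, $\Lambda_\eps\rightharpoonup G$ locally in $Q$ as measures. We can then pass to the limit in \eqref{EL}. With $L=\partial_t-\Delta$ on $M\times\R$, we find
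\begin{equation}\label{limG}
Ld^2(u,p)\leq-2G+G\big(d^2(u,p)+1-|p|^2\big)\quad\text{in }Q\,,\qquad\forall\,p\in Y\,.
\end{equation}
In particular, $(u,G)$ is a solution pair in $Q$.

\begin{lem}\label{lem:time}
If $(u,\Lambda)$ is a solution pair with $|u|=1$ and $\Lambda$ bounded, then $u$ is locally Lipschitz in time.
\end{lem}

\begin{proof}
Apply \eqref{kato} to the pair and its translate by $h$ in time. The function $f_h:=d^2(u(\cdot,\cdot+h),u)$ satisfies $Lf_h\leq(2\|\Lambda\|_\infty+C)f_h$. Its integral over compact sets is $O(h^2)$, because $|\partial_tu|\in L^2_{\rm loc}$. By \eqref{mean}, $f_h=O(h^2)$ locally uniformly.
\end{proof}

Thus $u$ is locally Lipschitz in space and time outside $\Sigma$, and Part iv is proved.

We now identify $G$. Let $z_0\in Q$ be a Lebesgue point of $G$ at which Kirchheim's expansion holds for $u$. In normal coordinates put $\varphi_h(z):=h^{-n-1}\varphi((z-z_0)/h)$, where $0\leq\varphi\in C_c^\infty(\R^{n+1})$ has integral one. Testing \eqref{limG} with $\varphi_h$, for $p=u(z_0)$, gives
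\[
2\iint G\varphi_h\leq\iint d^2(u,u(z_0))\big(\Delta\varphi_h+\partial_t\varphi_h+G\varphi_h\big)\,.
\]
The last two terms contribute $O(h)$. As $h\to0$ we obtain
\[
2G(z_0)\leq\int_{\R^{n+1}}\Pi_u(z_0)(\xi,\xi)\,\Delta_x\varphi(\xi)\,\d\xi=2|\nabla u|^2(z_0)\,.
\]
Hence $G=|\nabla u|^2$, and \eqref{weak} holds outside $\Sigma$. In other words, for $p\in X$ and $f:=\ip up$,
\begin{equation}\label{tested}
\iint\big(\varphi\,\partial_tf+\nabla\varphi\cdot\nabla f\big)\geq\iint\varphi|\nabla u|^2f
\end{equation}
for all Lipschitz $\varphi\geq0$ with compact support in the regular set.

It remains to remove $\Sigma$. Let $0\leq\varphi\in C_c^\infty(M\times(0,\infty))$. Let $\delta$ be the parabolic distance from $\Sigma$, and set $\zeta_r:=\min\{1,(\delta/r-1)_+\}$. This function is Lipschitz, with $|\nabla\zeta_r|\leq1/r$. By \eqref{count}, the set $N_r:=\{\delta\leq2r\}\cap\operatorname{supp}\varphi$ has measure $O(r^2)$. Therefore
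\[
\Big|\iint\varphi\,\nabla\zeta_r\cdot\nabla f\Big|\leq\|\varphi\|_\infty\,r^{-1}|N_r|^{1/2}\,\|\nabla f\|_{L^2(N_r)}\to0\,.
\]
Use \eqref{tested} with $\varphi\zeta_r$ and let $r\to0$. The remaining terms converge by dominated convergence. So \eqref{tested} holds for $\varphi$, and Part iii is proved.

\subsection{Lipschitz data and uniqueness}
Set $\phi_{x,r}:=\exp(-\dist(\cdot,x)/r)$ and $\mu_0:=\frac12|\nabla u_0|^2\d x$. Since $|\nabla\phi_{x,r}|\leq\phi_{x,r}/r$,
\[
\phi_{x,r}|\partial_tu_\eps|^2+\Pi_{u_\eps}(\partial_t,\nabla\phi_{x,r})\geq-\frac{e_\eps\phi_{x,r}}{2r^2}\,.
\]
Use \eqref{balance2} with $\varphi=\theta(t)\phi_{x,r}$, $\theta\geq0$. As $\eps|\partial_tu_\eps|^2\to0$ in $L^1$, we get
\[
\frac{\d}{\d t}\mu_t(\phi_{x,r})\leq\frac1{2r^2}\mu_t(\phi_{x,r})\qquad\text{in }\mathcal D'(0,\infty)\,.
\]
By \eqref{mu}, $\mu_t(\phi_{x,r})\leq E_0-\frac12\int_M(1-\phi_{x,r})|\nabla u(t)|^2$. By (S2), the upper limit of the right-hand side as $t\to0$ is at most $\mu_0(\phi_{x,r})$. Gronwall's lemma thus gives, for $s=0$ and for almost every $s>0$,
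\begin{equation}\label{forward}
\mu(\overline Q_r(x,t))\leq Cr^2\mu_s(\phi_{x,r})\qquad\text{whenever }r^2<t-s\leq4r^2\,.
\end{equation}

Let $|\nabla u_0|\leq\ell$, so that $\mu_0(\phi_{x,r})\leq C\ell^2r^n$. For $r=\sqrt t/2$ and $s=0$, \eqref{forward} gives $\mu(\overline Q_r(x,t))\leq C\ell^2r^{n+2}$. If $t\leq T_0$ and $c$ is small, then $r\leq r_0$ and this is less than $\eta r^n$. So $\Sigma_t=\emptyset$, and \eqref{sup} gives $|\nabla u(t)|\leq C\ell$. Together with \eqref{holder}, this makes $u$ continuous up to $t=0$.

For $t\geq T_0$ take $r=\sqrt{T_0}/2$. Then $\mu(\overline Q_r(x,t))\leq2r^2E_0$, which is less than $\eta r^n$ under the smallness assumption of Part v. In that case $\Sigma=\emptyset$.

Now let $[0,T]$ be free of singular times. Then $|\nabla u|\leq\ell_1$ on $M\times[0,T]$ for some $\ell_1$. Let $w$ be a continuous weak solution with datum $u_0$, and set $D:=d^2(u,w)$. As long as $D\leq1$ on $M$,
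\[
|\nabla w|^2D\leq2\big(|\nabla w|-|\nabla u|\big)^2+2\ell_1^2D\,,
\]
and \eqref{kato} gives $\frac{\d}{\d t}\int_MD\leq(3\ell_1^2+C)\int_MD$. By Gronwall's lemma and continuity, $D=0$ on $M\times[0,T]$. In particular, all subsequential limits of $u_\eps$ agree on $[0,T_0]$. This proves Part v.

\subsection{Long-time behavior}
Choose $\eps_k\to0$ such that the $L^2$-distance between $u_{\eps_k}(t)$ and $u(t)$ is at most $1/k$ for $t\leq2k$. The translates $u_{\eps_k}(\cdot,k+\cdot)$ still satisfy \eqref{EL}, \eqref{global}, and Proposition~\ref{prop:small}. Hence Subsections~\ref{ss:comp}--\ref{ss:eq} apply to them, except for the initial condition. A subsequence converges to a weak solution $u_\infty$ with the regularity of Part iv.

The corresponding translates of $u$ have the same limit. By \eqref{energy} and \eqref{holder}, this limit does not depend on time. The slice at $t=1$ of its singular set has the properties required in Part vi. The proof of Theorem~\ref{thm:main} is complete.

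\subsection{Surfaces}
We prove Corollary~\ref{cor:surf}. Let $n=2$. Since $\sup_x\mu_0(\phi_{x,r})\to0$ as $r\to0$, \eqref{forward} shows that $\Sigma_t=\emptyset$ for small $t$. If $\Sigma\neq\emptyset$, there is thus a first singular time $T_1>0$. The set $\Sigma_{T_1}$ is finite by Part iv.

Let $x\in\Sigma_{T_1}$. By \eqref{forward}, $\mu_s(\phi_{x,r})\geq c$ for small $r$ and almost every $s\in(T_1-2r^2,T_1-r^2)$. For $R>r$ we have $\phi_{x,R}\geq\phi_{x,r}$, so \eqref{mu} gives
\[
\frac12\int_M(1-\phi_{x,R})|\nabla u(s)|^2\leq E_0-c\,.
\]
Letting $r\to0$ and then $R\to0$, we find $E(u(T_1))\leq E_0-c$.

After time $T_1$, replace $u$ by a solution given by Theorem~\ref{thm:main} for the datum $u(T_1)$. The resulting map is Sobolev and satisfies \eqref{energy}. It is a weak solution, because \eqref{tested} contains no time derivative of $\varphi$.

Near a point of $M\setminus\Sigma_{T_1}$ the new datum is Lipschitz. For $x'$ near that point we thus have $\int_M\phi_{x',r}|\nabla u(T_1)|^2=O(r^2)$, uniformly in $x'$. By \eqref{forward} and \eqref{sup}, the gradient stays bounded there shortly after $T_1$. Lemma~\ref{lem:time} then gives Lipschitz continuity across $t=T_1$, away from $\Sigma_{T_1}$.

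Each restart lowers the energy by at least $c$. After finitely many restarts we therefore reach a solution with empty singular set.

\section{Equivalence with the classical formulation}\label{sec:equiv}

We prove Proposition~\ref{prop:equiv}. Let $u$ be a weak solution and $w\in W^{1,2}(M;X)$. Write \eqref{pair} for $(u,|\nabla u|^2)$ with $p=w(x')$. Test it with $\theta(t)k_h(x,x')$, $\theta\geq0$, and integrate in $x'$. By Lemma~\ref{lem:mixed}, the limit $h\to0$ gives
\[
\frac{\d}{\d t}\int_Md^2(u,w)\leq\int_M\Big(2|\nabla u||\nabla w|-2|\nabla u|^2+|\nabla u|^2d^2(u,w)\Big)\,.
\]
Young's inequality yields \eqref{EVI}.

Now let $(X,g)$ be a smooth closed manifold. The usual weak formulation states that
\[
\mathcal T(\varphi,Z):=\iint\Big(\varphi\,g(\partial_tu,Z(u))+g\big(\nabla u,\nabla(\varphi Z(u))\big)\Big)=0
\]
for all test functions $\varphi\geq0$ and all smooth vector fields $Z$ on $X$. Set $f_p:=\ip\cdot p$. As $X$ is $\CAT(1)$, $f_p$ is smooth on $\{f_p>-1\}$. On this set,
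\[
|\nabla f_p|^2=1-f_p^2\,,\qquad\nabla^2f_p+f_pg\leq0\,,
\]
and near $p$ we have $|\nabla^2f_p+f_pg|=O(d_X^2(\cdot,p))$, uniformly in $p$. For smooth $\theta$ compactly supported in $\{f_p>-1\}$ and $\psi:=\varphi\,\theta(u)$,
\begin{equation}\label{T}
\mathcal T(\varphi,\theta\nabla f_p)=\iint\Big(\psi\,\partial_t(f_p(u))+\nabla\psi\cdot\nabla(f_p(u))+\psi\,\nabla^2f_p(\nabla u,\nabla u)\Big)\,.
\end{equation}

Assume \eqref{weak}. By approximation, \eqref{tested} holds for bounded nonnegative $W^{1,2}$ test functions with compact support. For $\theta\geq0$, \eqref{T} thus gives
\[
\mathcal T(\varphi,\theta\nabla f_p)\geq\iint\varphi\,\theta(u)\,(\nabla^2f_p+f_pg)(\nabla u,\nabla u)\,.
\]
Fix $Z$ and a small $r>0$. Given $a\in X$ and an orthonormal basis $(\xi_i)$ of $T_aX$, the points $p=\exp_a(\pm r\xi_i)$ satisfy $\nabla f_p(a)=\pm(\sin r)\xi_i$. Near $a$, the field $Z$ is then a combination of these gradients with smooth nonnegative coefficients of size $O(1/r)$. A partition of unity gives a finite sum
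\[
Z=\sum_j\theta_j\nabla f_{p_j}\,,\qquad\theta_j\geq0\,,\qquad\sum_j\theta_j=O(1/r)\,,\qquad\operatorname{supp}\theta_j\subset B_{2r}(p_j)\,.
\]
Hence $\mathcal T(\varphi,Z)\geq-O(r)\iint\varphi|\nabla u|^2$. Letting $r\to0$ and replacing $Z$ by $-Z$, we get $\mathcal T(\varphi,Z)=0$.

Conversely, assume $\mathcal T=0$. In \eqref{T} take $\theta=\beta(f_p)$,  where $\beta$ is smooth, $\beta=0$ near $-1$, $\beta=1$ on $[-1+\delta,1]$, and $0\leq\beta'\leq2/\delta$. Then $\beta'(f_p)|\nabla f_p|^2\leq4$. With $f:=f_p(u)$ we find
\[
\iint\beta(f)\big(\varphi\,\partial_tf+\nabla\varphi\cdot\nabla f\big)\geq\iint\varphi\,\beta(f)f|\nabla u|^2-4\iint_{\{-1<f<-1+\delta\}}\varphi|\nabla u|^2\,.
\]
Let $\delta\to0$. On $\{f=-1\}$ the derivatives of $f$ vanish almost everywhere and $f|\nabla u|^2\leq0$. We obtain \eqref{tested}, and hence \eqref{weak}. This concludes the proof.

\end{document}
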